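\documentclass[aps,a4paper,amsmath,amssymb]{revtex4}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\sq}{\mathsf{S}}

\begin{document}

\title{Exact length and time scales of melting in the two-dimensional Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations of the ten-state Potts model indicate that melting just above a first order transition has three features of a glass former: a super-exponential relaxation time, a diverging point-to-set length and a diverging dynamical susceptibility. We prove all three on the square lattice for every $q\ge5$. The point-to-set length diverges with exponent exactly one, and we obtain its amplitude and the full scaling function of the magnetization. In samples comparable to this length, the melting time of the heat-bath dynamics obeys a Vogel-Fulcher law with an exact constant. In the thermodynamic limit we determine this constant within a factor of three. The main tool is a Wulff construction for the order-disorder interface.
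\end{abstract}

\maketitle

An ordered phase heated slightly above its melting point can survive for a very long time. Krzakala and Zdeborov\'a \cite{KZ} observed that its decay reproduces much of the phenomenology of super-cooled liquids. In finite dimension their evidence came from nucleation arguments and from simulations of the ten-state Potts model, where they found: (a) a plateau in the magnetization, whose duration $\tau$ grows faster than any power of $1/(T-T_c)$; (b) a point-to-set length, fitted by $\xi\propto(T-T_c)^{-0.8(1)}$; (c) a growing peak in the dynamical susceptibility. Later numerical and scaling studies support the nucleation picture behind these findings \cite{JB,PPV,PRV}.

This picture is a theorem for the two-dimensional Ising model in a small field. Schonmann and Shlosman found the size at which a box ceases to follow its boundary \cite{SS96} and the lifetime of the metastable phase \cite{SS98}. Gaudilli\`ere, Milanesi and Vares \cite{GMV} described the transition time in boxes of that size. These works use the spin-flip symmetry between the two phases and the monotonicity of the dynamics. In the melting of the Potts model no such spin symmetry relates the phases, and the dynamics is not monotone.

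Much is now known about the Potts model at $T_c$ itself: the discontinuity of the transition \cite{DGHMT}, the Gibbs states \cite{GM}, the latent heat \cite{DA}, the fluctuations and wetting of flat interfaces \cite{DGO}, the isotropy of the correlation length as $q\downarrow4$ \cite{MM}, and slow mixing on the torus \cite{GL}. Rapid mixing holds at each fixed $T>T_c$ \cite{BGPZ}, and boundary-induced shifts of the transition can be treated by contour expansions when $q$ is large \cite{BK}. To our knowledge, none of these results gives the rate at which $\xi$ or $\tau$ diverges as $T\downarrow T_c$.

Here we determine these rates for all $q\ge5$. Let $\Delta$ be the latent heat, $\Gamma$ the order-disorder surface tension along an axis and $A$ the area of the Wulff shape. For a box with ordered walls whose side is a fixed multiple of $\xi$, larger than $\xi$, we prove
\be
\xi\sim\frac{2\Gamma+\sqrt A}{\Delta\,(\beta_c-\beta)},\qquad
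\ln\tau\sim\frac{A}{\Delta\,(\beta_c-\beta)},\qquad
\chi_{\max}\asymp\frac1{(\beta_c-\beta)^2}.
\label{main}
\ee
The law for $\tau$ extends to all larger samples with $\ln L\ll\xi$. It holds within a factor of three in $\ln\tau$ for samples of any larger size.

The paper is organized as follows. Section I defines the model. Section II states the droplet estimates at $T_c$ and derives the free energy of a box. Section III treats the three scales of eq.~(\ref{main}), and section IV treats large samples. We end by discussing what remains unproved. The droplet estimates are proved in the appendix.

\section{Bulk melting in the Potts model}

Spins $\sigma_x\in\{1,\dots,q\}$, with $q\ge5$, live on the square lattice. A configuration has weight $e^{\beta N(\sigma)}$, where $N$ counts the \emph{satisfied} bonds, those with equal spins at both ends. A sample has \emph{ordered walls} if all spins outside it equal $1$. The magnetization of an $L\times L$ sample is
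\be
m=\frac1{L^2}\sum_x\frac{q\,\delta_{\sigma_x,1}-1}{q-1}.
\label{mag}
\ee
In the heat-bath dynamics each spin is redrawn at rate one from its conditional law. We write $\bar m(t)$ for the mean of $m$ at time $t$, and $t_{\rm rel}$ for the inverse spectral gap.

We use the random-cluster representation \cite{Grimmett}. For a finite bond set $E$, the free and wired measures $\phi^0_E$ and $\phi^1_E$ have weight $v^{|\omega|}q^{k(\omega)}$ with $v=e^\beta-1$. All bonds outside $E$ are declared closed for $\phi^0_E$ and open for $\phi^1_E$. The measures are taken at $\beta_c=\ln(1+\sqrt q)$ unless $\beta$ is displayed, and $\phi^0,\phi^1$ are their infinite-volume limits. We use the following standard properties freely:
\begin{itemize}
\item the FKG inequality, and monotonicity in $\beta$ and in the boundary condition;
\item finite energy: changing one bond changes a weight by a bounded factor;
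\item duality, which exchanges free and wired measures at $\beta_c$;
\item the Markov property: after some clusters of a free measure are revealed, the remaining bonds have a free measure, and likewise for the dual clusters of a wired measure.
\end{itemize}

Two deeper results are needed. First, at $\beta_c$ the $q$ ordered states and the disordered state are distinct and ergodic \cite{DGHMT}, and every Gibbs state is a mixture of them \cite{GM}. Second, the clusters of $\phi^0$ have exponentially decaying radius \cite{DGHMT}. Hence
\be
\nu(x)=-\lim_{n\to\infty}\frac1n\ln\phi^0(0\leftrightarrow\lfloor nx\rfloor)
\ee
is a norm with the symmetries of the lattice, and $\phi^0(0\leftrightarrow x)\le e^{-\nu(x)}$ by FKG.

Let $m_c>0$ be the magnetization of the first ordered state. Let $e_o>e_d$ be the numbers of satisfied bonds per site in the ordered and disordered states. We set
\be
\Delta=e_o-e_d,\qquad h=\Delta\,(\beta_c-\beta).
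\ee
The \emph{melting time} $\tau$ is the first time at which $\bar m(t)\le m_c/2$.

The surface tension will turn out to be $\nu/2$. This is Antonov's rule, established for flat interfaces at large $q$ in \cite{MMRS} and used in \cite{BJ}. For a convex set $K$ we therefore define
\be
W(K)=\frac12\oint_{\partial K}\nu(dx),\qquad
\Omega=\{y:\ y\cdot x\le\nu(x)/2\ \text{ for all }x\}.
\ee
The boundary of a segment is counted twice. The constants of the problem are
\be
\Gamma=\frac{\nu(1,0)}2,\qquad A=|\Omega|,\qquad \kappa=4\Gamma^2-A,\qquad B_c=2\Gamma+\sqrt A .
\ee
The Wulff shape $\Omega$ lies in $[-\Gamma,\Gamma]^2$ and contains $(\pm\Gamma,0)$ and $(0,\pm\Gamma)$. Thus $2\Gamma^2\le A\le4\Gamma^2$ and $0\le\kappa\le A$. Below, $C$ and $c$ denote positive constants that may change from line to line.

\section{Nucleation theory at coexistence}

\subsection{The cost of a droplet}

A disordered droplet in the ordered phase is a large dual cluster of a wired measure. Let $W_z$ be the value of $W$ on the convex hull of the dual cluster of $z$. Let $[K]$ be the set of bonds with midpoint in $K$. For $F\subset E$ put
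\be
Y(F,E)=\frac{\phi^1_E(F\text{ closed})}{\phi^0_E(F\text{ closed})}\le1,
\ee
and let $Y_\beta$ be the same ratio at $\beta$.

\begin{proposition}\label{p1}
(a) If $D$ is convex with the origin in its interior and $0<\delta<1$, then
\[
Y\big([n(1-\delta)D],[nD]\big)\ge e^{-nW(D)-o(n)} .
\]
For each $\eta>0$ there are $w_0,h_0>0$ such that the following hold for every finite $E$ and every dual site $z$.

(b) $\phi^1_E(W_z\ge w)\le e^{-(1-\eta)w}$ for $w\ge w_0$.

(c) $\phi^1_{E,\beta}(w\le W_z<w+1\mid{\cal R})\le e^{-(1/2-\eta)w}$ for $0<h<h_0$, $w_0\le w\le2A/h$ and every nonempty increasing event ${\cal R}$.
\end{proposition}

Parts (a) and (b) are the two halves of a Wulff construction. Part (c) controls subcritical droplets above $T_c$.

\subsection{The best droplet in a square}

Let $\sq$ be the unit square centred at the origin. The following variational problem was solved in \cite{SS96}. We include a short derivation.

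Put $s_w=A/4\Gamma^2\ge1/2$. For $s\le s_w$ let $K_s=\sqrt{s/A}\,\Omega$. For $s>s_w$ let $K_s=(1-2\Gamma r)\sq+r\Omega$, where $s=1-\kappa r^2$; this is a square with rounded corners. The sets $K_s$ increase continuously from a point to $\sq$. They have area $s$, and $W(K_s)=\iota(s)$ with
\be
\iota(s)=\begin{cases}2\sqrt{As},& s\le s_w,\\ 4\Gamma-2\sqrt{\kappa(1-s)},& s\ge s_w.\end{cases}
\ee
We claim that for any finite family of convex sets $K^i\subset\sq$,
\be
\sum_iW(K^i)\ge\iota\Big(\Big|\bigcup_iK^i\Big|\Big).
\label{iso}
\ee

In terms of the mixed area $M$ we have $W(K)=2M(K,\Omega)$, and Minkowski's inequality reads $M(K,K')^2\ge|K||K'|$ \cite{Schneider}. This gives $W(K)\ge2\sqrt{A|K|}$, and in particular $\iota(s)\ge2\sqrt{As}$ for all $s$. If $K\subset\sq$ has area $s\in(s_w,1)$, then $M(K,\sq)\le1$, so
\[
s\le M(K,K_s)\le1-2\Gamma r+rW(K)/2 .
\]
Equality holds for $K=K_s$. This proves (\ref{iso}) for one set.

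Replacing two intersecting sets by their convex hull does not increase $\sum W$, because $W$ is a positive linear functional of the support function. We may thus take the sets disjoint, and it remains to see that $\iota$ is subadditive. We have $\iota'(x)\le\sqrt{A/\min(x,1-x)}$. If $t\le s$ and $s+t\le1$, then $\min(x,1-x)\ge s+t-x$ on $[s,s+t]$. Therefore $\iota(s+t)-\iota(s)\le2\sqrt{At}=\iota(t)$, which proves (\ref{iso}).

When $hL\to B$, a droplet of area $sL^2$ will have free energy $LG(s)$, where
\be
G(s)=\iota(s)-Bs .
\ee
For $B<B_c$ the unique minimum of $G$ is at $s^*=0$. For $B>B_c$ the function $G$ has three monotone pieces:
\begin{itemize}
\item it rises from $0$ to $A/B$ at $s_b=A/B^2$;
\item it falls to its unique minimum $4\Gamma-B-\kappa/B<0$ at $s^*=1-\kappa/B^2$;
\item it rises by $\kappa/B\le A/B$ between $s^*$ and $1$.
\end{itemize}
Consequently, for $B>B_c$,
\be
\max_{s'\le s}\,[G(s)-G(s')]=A/B,\qquad G(s)>0\ \text{ for }0<s<4A/B^2 .
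\label{barrier}
\ee

\subsection{The free energy of a box}

Fix a convex set $D\subset\sq$ with the origin in its interior. Let $V$ be the set of sites in $LD$, with the lattice placed so that $L\sq$ contains $L^2$ sites. Let $E$ be the set of bonds touching $V$. Write $\mu_\beta$ for the Potts measure on $V$ with ordered walls, and $\mu_c$ for $\mu_{\beta_c}$. We keep the normalization $L^{-2}$ in (\ref{mag}), and measure the molten area through the energy:
\be
a(\sigma)=\frac{e_o|V|-N(\sigma)}{\Delta L^2}.
\ee
Changing the temperature is then an exact tilt,
\be
\mu_\beta=\frac{e^{hL^2a}}{\zeta(D)}\,\mu_c,\qquad\zeta(D)=\mu_c\big(e^{hL^2a}\big).
\label{tilt}
\ee

\begin{proposition}\label{p2}
The spins under $\mu_c$ can be coupled to a variable $u\in[0,|D|]$ such that $\mu_c(u\ge s)\le e^{-L\iota(s)+o(L)}$, uniformly in $s$. For each $\eta>0$, outside an event whose probability decays faster than exponentially in $L$,
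\be
-\eta\le a\le u+\eta,\qquad\big|m-m_c(|D|-u)\big|\le m_c(u-a)+\eta .
\label{constraint}
\ee
\end{proposition}

The variable $uL^2$ is the area covered by the hulls of the large dual clusters.

Now let $L\to\infty$ with $hL\to B<\infty$. The tilt is at most $e^{CL}$, so the exceptional event can be ignored. Dividing the range of $u$ into small intervals gives, for every closed set $S$ of values of $(a,m)$,
\be
\mu_c\big(e^{hL^2a};S\big)\le\exp\Big(-L\min\big[\iota(u)-Ba\big]+o(L)\Big).
\label{upper}
\ee
The minimum is over $(a,m)\in S$ and $u\in[0,|D|]$ satisfying (\ref{constraint}) with $\eta=0$. Since $0\le a\le u$ there, we obtain in particular
\be
\ln\zeta(D)\le-L\min_{s\le|D|}G(s)+o(L).
\label{zup}
\ee

For a bound in the other direction take $F=[L(1-\delta)D]$. With $Z^0,Z^1$ the free and wired partition functions on $E$,
\[
Y_\beta(F,E)=\frac{Z^1(F\text{ closed})}{Z^0(F\text{ closed})}\;\frac{Z^0}{Z^1}.
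\]
Lower the inverse temperature from $\beta_c$ to $\beta$. The first ratio is multiplied by at least $e^{-Ch|E\setminus F|}\ge e^{-C\delta L}$. The function $Z^1$ is multiplied by exactly $e^{-(\beta_c-\beta)e_o|V|}\zeta(D)$. By Jensen's inequality and monotonicity, $Z^0$ is multiplied by at least $e^{-(\beta_c-\beta)e_d|E|/2}$. Also $|E|=2|V|+O(L)$, and $Y$ increases with $E$. Proposition \ref{p1}(a) therefore gives
\be
\ln Y_\beta(F,E)+\ln\zeta(D)\ge L\big(B|D|-W(D)-C\delta\big)-o(L).
\label{key}
\ee
As $Y_\beta\le1$ and $\delta$ is arbitrary, $\ln\zeta(K_s)\ge-LG(s)-o(L)$.

Finally, $\ln\zeta(D)=\int_\beta^{\beta_c}\big(e_o|V|-\mu_b(N)\big)\,db$. Enlarging $D$ to $\sq$ lowers the probability that a bond of $E$ is satisfied. Each added bond, apart from $o(L^2)$ of them near the walls, is satisfied with probability at most $e_o/2+o(1)$. Hence $\ln\zeta(\sq)\ge\ln\zeta(K_s)-o(L)$ for every $s$. Together with (\ref{zup}),
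\be
\ln\zeta(\sq)=-L\min G+o(L).
\label{free}
\ee

\section{Melting in a box with ordered walls}

Throughout this section the sample is the $L\times L$ box, $\beta\uparrow\beta_c$, $L\to\infty$ and $hL\to B$.

\subsection{Point-to-set correlations}

\begin{theorem}\label{t1}
Under $\mu_\beta$, in probability,
\be
m\longrightarrow\begin{cases}m_c,& 0\le B<B_c,\\ m_c\,\kappa/B^2,& B>B_c.\end{cases}
\ee
Let $\xi$ be the smallest $L$ with $\mu_\beta(m)<\theta$, for a fixed $\theta\in(m_c\kappa/B_c^2,\,m_c)$. Then $h\xi\to B_c$.
\end{theorem}

\emph{Proof.} Write $\iota(u)-Ba=G(u)+B(u-a)$. On the allowed set this is minimal only at $a=u=s^*$, and there (\ref{constraint}) forces $m=m_c(1-s^*)$. By (\ref{tilt}), (\ref{upper}) and (\ref{free}), every closed set avoiding this point has exponentially small probability. The statement on $\xi$ follows by taking subsequences. Bounded values of $L$ play no role, since for them $\mu_\beta(m)\to\mu_c(m)\ge m_c$. $\square$

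This is the definition of $\xi$ used in \cite{KZ}, with $\theta=0.8$ at $q=10$. The exponent is thus exactly one, and the fitted value $0.8(1)$ is not the asymptotic one. The crossover sharpens into a jump, across which more than four fifths of the magnetization disappears.

\subsection{Melting and relaxation time}

We equilibrate the box at $T_c$, where it is ordered, and then raise the temperature.

\begin{theorem}\label{t2}
Let $B>B_c$ and $\eta>0$.

(a) Starting from $\mu_c$, we have $m\to m_c$ in probability, uniformly over $t\le e^{(A-\eta)/h}$.

(b) Starting from any configuration, we have $m\to m_c\kappa/B^2$ in probability, uniformly over $t\ge e^{(A+\eta)/h}$.

(c) $h\ln t_{\rm rel}\to A$, and $h\ln\tau\to A$ for the start $\mu_c$. Moreover, $t_{\rm rel}\le e^{(A+o(1))/h}$ uniformly over all choices of boundary spins.
\end{theorem}

\emph{The plateau.} By Proposition \ref{p2}, initially $|a|\le\eta_L$ with probability tending to one, for some $\eta_L\to0$. On this event (\ref{tilt}) gives $\mu_c\le e^{o(L)}\zeta(\sq)\mu_\beta$. Since $\mu_\beta$ is stationary, for all $t$ and $S$,
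\be
P\big(\sigma_t\in S,\ |a(\sigma_0)|\le\eta_L\big)\le e^{o(L)}\mu_c\big(e^{hL^2a};S\big).
\label{density}
\ee
One update changes $a$ by $O(L^{-2})$. To pass $s_b$, the chain must therefore be updated while $|a-s_b|=o(1)$. We have $\iota(u)-Ba\ge G(a)$ and $G(s_b)=A/B$. By (\ref{upper}) and (\ref{density}), the probability of passing $s_b$ before time $t$ is at most $o(1)+tL^2e^{-(A+o(1))/h}$.

Next take $S=\{a\le s_b,\ |m-m_c|\ge\eta'\}$. For $a\le s_b$ we have $\iota(u)-Ba\ge G(a)\ge0$. This vanishes only at $a=u=0$, where $m=m_c$. So $P(\sigma_t\in S)\to0$ uniformly in $t$, and (a) follows.

\medskip\emph{The upper bound on $t_{\rm rel}$.} We grow a droplet through the shapes $K_s$, one thin shell at a time, as in \cite{SS98}. A telescoping sum takes the place of the monotone couplings used there. Let $\pi$ be the Potts measure of the box with arbitrary boundary spins, and let ${\cal D}(f)=\sum_x\pi(\Var_xf)$ be its Dirichlet form.

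Fix $\delta>0$. Choose $0=s_0<\dots<s_J=1$ so that consecutive sets $K_{s_j}$ are within Hausdorff distance $\delta$. Put $D_j=(1-\delta+\delta j/J)K_{s_j}$. For $j\ge1$ let $V_j$ be the set of sites in $LD_j$, and put $V_{-1}=V_0=\emptyset$. Then $V_J$ is the whole box and $D_j\subset(1-\delta/J)D_{j+1}$.

Condition the infinite-volume measure $\phi^0_\beta$ on the event that all clusters meeting the box have diameter at most $\sqrt L$. This event has probability at least $1/2$ for large $L$, because $\phi^0_\beta$ is dominated by $\phi^0$. Colour the clusters independently, and call the resulting spin law $\lambda$. We claim that, whatever the spins outside $V_{j+1}$,
\be
\pi\big(\sigma_{V_j}\mid\sigma_{V_{j+1}^c}\big)\ge\rho\,\lambda(\sigma_{V_j}),\qquad
\rho=e^{-L(A/B+C\delta)-o(L)} .
\label{doeblin}
\ee

Let $E$ be the set of bonds touching $V_{j+1}$, and let $F=[L(1-\delta/2J)D_{j+1}]$. The bond measure $\psi$ associated with the left side is $\phi^1_{E,\beta}$, conditioned on the decreasing event that boundary sites of different colours are not connected. Let ${\cal C}$ be a possible collection of clusters meeting $V_j$, each of diameter at most $\sqrt L$. The set $F'$ of bonds touching ${\cal C}$ lies in $F$. Under $\psi$ and under $\phi^0_\beta$, the probability of ${\cal C}$ is the same explicit factor times the probability that $F'$ is closed. By FKG, and because $Y_\beta$ decreases in its first argument (see the appendix),
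\[
\psi(F'\text{ closed})\ge\phi^1_{E,\beta}(F'\text{ closed})\ge Y_\beta(F,E)\,\phi^0_\beta(F'\text{ closed}).
\]
The clusters are coloured in the same way under both measures, so (\ref{doeblin}) holds with $Y_\beta(F,E)/2$ in place of $\rho$. By (\ref{key}) and (\ref{zup}),
\[
\ln Y_\beta(F,E)\ge-L\Big[G(s_{j+1})-\min_{s\le s_{j+1}}G(s)+C\delta\Big]-o(L).
\]
Equation (\ref{barrier}) now proves the claim.

Define
\[
P_jf=\sum_{\sigma'_{V_j}}\lambda(\sigma'_{V_j})\,\pi\big(f\mid\sigma'_{V_j},\sigma_{V_{j+1}^c}\big),\qquad
g_j=\pi\big(f\mid\sigma_{V_j},\sigma_{V_{j+2}^c}\big).
\]
Then $P_{-1}f=f$, and $P_{J-1}f$ is constant. Jensen's inequality and (\ref{doeblin}) give $\|P_j\|\le\rho^{-1/2}$ on $L^2(\pi)$. The key identity is $P_jg_j=P_{j+1}g_j$, which holds because both sides average $g_j$ over the same marginal of $\lambda$. Hence
\[
\|P_jf-P_{j+1}f\|\le2\rho^{-1/2}\|f-g_j\| .
\]

Now $\|f-g_j\|^2$ is the mean conditional variance of $f$ in the shell $V_{j+2}\setminus V_j$. The shell has radial thickness $O(\delta L)$. If its sites are ordered by polar angle, each initial segment is joined to the rest of the shell by $O(\delta L)$ bonds. Canonical paths that change the spins in this order \cite{BKMP} give $\|f-g_j\|^2\le CL^2e^{C\delta L}{\cal D}(f)$. Summing over $j$,
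\[
\Var_\pi f\le\|f-P_{J-1}f\|^2\le CJ^2L^2\rho^{-1}e^{C\delta L}\,{\cal D}(f).
\]
Letting $L\to\infty$ and then $\delta\to0$ gives $t_{\rm rel}\le e^{(A+o(1))/h}$.

Every configuration has probability at least $e^{-CL^2}$, so the chain is close to equilibrium after a time $CL^2t_{\rm rel}$. With Theorem \ref{t1} this proves (b). Comparison with (a) gives the lower bound on $t_{\rm rel}$. Since $\kappa/B^2<1/2$, (a) and (b) also give the limit of $h\ln\tau$. $\square$

Theorems \ref{t1} and \ref{t2} combine into a relation of Adam-Gibbs type, $\ln\tau\sim(A/B_c)\,\xi$, from which the latent heat has dropped out.

\subsection{Dynamical heterogeneities}

The dynamical susceptibility of \cite{KZ} is $\chi(t)=\beta L^2\,\Var\,m(t)$. Let $\chi_{\max}$ be its supremum over $t$.

\begin{theorem}\label{t3}
For $B>B_c$ and the start $\mu_c$,
\be
\frac{4\beta_cm_c^2A^2}{B^2}-o(1)\le h^2\chi_{\max}\le\beta_cB^2+o(1).
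\ee
\end{theorem}

\emph{Proof.} The upper bound is $|m|\le1$. The probability of $\{a\le s_b\}$ is $1-o(1)$ at time zero and $o(1)$ in equilibrium. Choose a time at which it equals $1/2$. On this event $m=m_c+o(1)$ with high probability, as shown above.

Consider the set $S=\{a\ge s_b,\ m\ge m_c(1-4A/B^2)+\eta\}$. The constraints (\ref{constraint}) imply $m\le m_c(1-a)$, so on $S$ we have $s_b\le a\le4A/B^2-\eta/m_c$. There $G(a)$ is bounded away from zero, by (\ref{barrier}). By (\ref{upper}) and (\ref{density}), $S$ has vanishing probability.

The law of $m$ thus consists of two halves separated by a gap $4m_cA/B^2-o(1)$. Its variance is at least a quarter of the squared gap. $\square$

\section{Melting in large samples}

We now let $hL\to\infty$, with no upper limit on $L$. For the lower bound we start from a restricted ensemble in the spirit of \cite{PL}. Let ${\cal R}$ be the increasing event that $W_z<2A/h$ for all $z$, so that no droplet has reached the critical size. The \emph{super-heated state} is the joint spin-bond measure at $\beta$, with ordered walls, conditioned on ${\cal R}$.

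\begin{theorem}\label{t4}
Let $h\to0$ and $hL\to\infty$.

(a) For every initial condition, with periodic or arbitrary fixed boundary spins, $h\ln\tau\le A+o(1)$.

(b) Starting from the super-heated state, $\bar m(t)\to m_c$ uniformly over
\[
t\le\max\big(e^{(A/3-\eta)/h},\,L^{-2}e^{(A-\eta)/h}\big),
\]
for each $\eta>0$.

For this start, therefore, $A/3-o(1)\le h\ln\tau\le A+o(1)$ for all such $L$, and $h\ln\tau\to A$ if $h\ln L\to0$.
\end{theorem}

\emph{Proof of (a).} We use entropy production, following Holley \cite{Holley}. Let $f_s$ be the density at time $s$ with respect to the equilibrium measure $\pi$. The relative entropy is at most $CL^2$ and decreases at rate at least $4{\cal D}(\sqrt{f_s})$. Thus $\int_0^t{\cal D}(\sqrt{f_s})\,ds\le CL^2$.

Fix $B>B_c$. Cover a fraction $1-o(1)$ of the sample by disjoint boxes $b$ of side $\ell=\lfloor B/h\rfloor$. Let $\pi_b$ be the conditional expectation given the spins outside $b$. By Jensen's inequality and Theorem \ref{t2}(c),
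\[
\sum_b\pi\big[(\sqrt{f_s}-\sqrt{\pi_bf_s})^2\big]\le2\sum_b\pi\big(\Var_b\sqrt{f_s}\big)\le e^{(A+o(1))/h}\,{\cal D}(\sqrt{f_s}).
\]
Take $t=e^{(A+\eta)/h}$. Averaged over $b$ and over $s\le t$, the Hellinger distance between $f_s\pi$ and $(\pi_bf_s)\pi$ tends to zero, and so does the total variation distance.

Under the second measure, $b$ is in equilibrium given its boundary. The absolute value of its mean magnetization is then at most the mean fraction of its sites connected to the boundary. This is at most the value with ordered walls, $m_c\kappa/B^2+o(1)$. As $B$ is arbitrary, $t^{-1}\int_0^t|\bar m(s)|\,ds\to0$, and so $\tau\le t$.

\medskip\emph{Proof of (b).} Extend each update at $x$ by redrawing the four adjacent bonds, a satisfied bond being open with probability $1-e^{-\beta}$. This dynamics is reversible for the joint measure, and its spins follow the heat-bath dynamics. The \emph{restricted} dynamics rejects the moves that leave ${\cal R}$. The super-heated state is stationary for it.

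A move at $x$ can be rejected only if the distinct dual clusters around $x$, of which there are at most four, have total $W$ at least $2A/h-C$. Reveal them one at a time and apply Proposition \ref{p1}(c) to each. Summing over their $O(h^{-4})$ possible sizes shows that rejections occur at rate at most $e^{-(A-o(1))/h}$ per site.

Run the two dynamics with the same clocks and random numbers. A disagreement of spins can arise only at a rejection, and it spreads only along chains of neighbouring updates. In time $t$ such chains reach on average at most $C\min(L,1+t)^2$ sites. The mean fraction of disagreeing spins is therefore at most
\[
Ct\min(L,1+t)^2\,e^{-(A-o(1))/h}.
\]
This tends to zero in the stated range of $t$.

It remains to show that $\bar m(0)\to m_c$. Take a site $x$ far from the walls and a large fixed $M$. Reveal the dual clusters that meet the exterior of the box of radius $2M$ around $x$. By Proposition \ref{p1}(c), the probability that one of them enters or surrounds the box of radius $M$ is small, uniformly in $h$ and $L$. Otherwise what remains is a wired measure on a domain between the two boxes, and for small $h$ the event ${\cal R}$ does not constrain it. Letting $h\to0$ and then $M\to\infty$, the probability that $x$ is connected to the walls tends to $\phi^1(0\leftrightarrow\infty)=m_c$. $\square$

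\section{Discussion}

The amplitudes in eq.~(\ref{main}) involve only the latent heat and the correlation length at $T_c$. With $2\cosh\gamma=\sqrt q$, it is known that \cite{DA,DGHMT}
\[
\Delta=2\Big(1+\frac1{\sqrt q}\Big)\tanh\frac\gamma2\,\prod_{j\ge1}\tanh^2(j\gamma),\qquad
\nu\big(\tfrac12,\tfrac12\big)=\gamma+2\sum_{j\ge1}\frac{(-1)^j}j\tanh(j\gamma).
\]
For orientation, take $q=10$ and neglect the anisotropy of $\nu$. Then $\Delta\approx0.696$ and $\Gamma\approx0.047$, which give $\xi\approx0.126/(T-T_c)$ and $\ln\tau\approx0.0050/(T-T_c)$. At the lowest temperature of the melting runs in \cite{KZ}, the barrier $A/h$ is then only about $5$. The prefactors, which we do not control, should matter there.

Three points remain open. First, our lower bounds on $\tau$ start from the ordered state at $T_c$ or from the super-heated state. The simulations of \cite{KZ} start from the configuration with all spins equal. Our upper bounds cover that start, but our lower bounds do not. Second, in the thermodynamic limit we confine $h\ln\tau$ to $[A/3,A]$. Nucleation followed by linear growth predicts $A/3$ \cite{RTMS}, and this is a theorem for the Ising model \cite{SS98}. Third, Theorem \ref{t3} concerns samples of size comparable to $\xi$. We have not proved the power law between $\chi_{\max}$ and $\tau$ reported in \cite{KZ} for large samples.

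\appendix
\section*{Appendix: Droplets in the random-cluster model}

The two phases are related by duality, but one cannot dualize only the inside of a droplet without losing a factor exponential in its perimeter. We instead multiply the cost of a disordered droplet by that of an ordered one. The two costs are equal by duality, and their product depends only on an annulus around the interface.

\subsection{A cross ratio}

For $F\subset E$ let $Y'(F,E)=\phi^0_E(F\text{ open})/\phi^1_E(F\text{ open})$. The density of $\phi^1_E$ with respect to $\phi^0_E$ is increasing, and hence so is the ratio of their marginals on $F$. Its extreme values are $Y$ and $1/Y'$. For every event $S$ depending only on $F$, it follows that
\be
\phi^1_E(S)\ge Y(F,E)\,\phi^0_E(S),\qquad\phi^0_E(S)\ge Y'(F,E)\,\phi^1_E(S).
\label{mlr}
\ee
In particular $Y$ and $Y'$ decrease with $F$. They increase with $E$, by comparison of boundary conditions. All this holds at any $\beta$.

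Let $Z^{ij}$ be the partition function of $R=E\setminus F$ when the bonds outside $E$ are in state $i$ and those of $F$ are in state $j$. Clusters are counted in a large fixed box. The partition functions of $E$ cancel in the product
\be
X=YY'=\frac{Z^{10}Z^{01}}{Z^{00}Z^{11}}.
\label{cross}
\ee
For convex sets $K\subset D$ write $Y(K,D)=Y([K],[D])$, and similarly for $Y'$ and $X$. At $\beta_c$, duality gives $Y'(K,D)=Y(K+z,D+z)$ with $z=(\frac12,\frac12)$. Let $K^{+r}$ and $K^{-r}$ denote $K$ enlarged and shrunk by a distance $r$. By monotonicity, both $Y(K,D)^2$ and $Y'(K,D)^2$ lie in the interval
\be
\big[\,X(K^{+1},D^{-1}),\ X(K^{-1},D^{+1})\,\big].
\label{sandwich}
\ee

\subsection{Proof of Proposition \ref{p1}(a)}

Let ${\cal N}$ be the event that no open path in $R$ joins an endpoint of a bond of $F$ to an endpoint of a bond outside $E$. We first show that
\be
X\ge\phi^1_R({\cal N}).
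\label{wet}
\ee
This is a random-cluster form of the wetting inequality of \cite{Wetting}.

Let $k^{ij}(\omega)$ be the cluster count in $Z^{ij}$. Put $O=q^{k^{10}-k^{00}}$, $I=q^{k^{01}-k^{00}}$ and $U=q^{k^{11}-k^{00}}$, and let $\langle\cdot\rangle$ be the average under $\phi^0_R$. Then $X=\langle O\rangle\langle I\rangle/\langle U\rangle$. On ${\cal N}$ we have $U=OI$, so $\phi^1_R({\cal N})=\langle OI1_{\cal N}\rangle/\langle U\rangle$.

Reveal the clusters touching the outer boundary. They determine $O$ and ${\cal N}$. On ${\cal N}$, the increasing function $I$ depends only on the remaining bonds, which have a free measure on a subset of $R$. Its conditional mean is thus at most $\langle I\rangle$, and (\ref{wet}) follows.

Now choose a convex polygon $P$ whose boundary lies strictly between those of $(1-\delta)D$ and $D$. Follow $\partial(nP)$ by lattice steps $x$ of large but bounded length, with $\sum\nu(x)\le(2W(D)+\eta)n$. Free measures increase to $\phi^0$. So each step is made by a dual path inside a box of fixed size with probability at least $e^{-\nu(x)-\eta|x|}$. By FKG, all steps are made with probability at least $e^{-(2W(D)+C\eta)n}$, and then ${\cal N}$ occurs. Equations (\ref{wet}) and (\ref{sandwich}) complete the proof. $\square$

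\subsection{The matching bound for polygons}

Let $Q$ be a convex polygon with integer corners. In this subsection and the next, constants may depend on $Q$. We show that for small $\delta$ and large $n$,
\be
X\big(nQ^{-\delta},nQ^{+\delta}\big)\le e^{-2nW(Q)+C\delta n}.
\label{poly}
\ee

The ratio (\ref{cross}) is defined for any graph with an outer and an inner set of marked sites, the index $1$ meaning that the set is wired. Deleting a bond or changing one mark changes $\ln X$ by $O(1)$. Over disjoint pieces $\ln X$ is additive, up to $O(1)$ per piece. A piece with $j$ marked sites has $|\ln X|=O(j)$.

Cut the annulus across, on both sides of each corner. This removes $O(\delta n)$ bonds. It leaves corner pieces with $O(\delta n)$ marked sites, and one straight strip $\Sigma_x$ of width $2\delta n$ for each side vector $x$ of $Q$. Hence
\[
\ln X=\sum_x\ln X(\Sigma_x)+O(\delta n).
\]

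Along the inner side of $\Sigma_x$ attach a rectangle $T$ of width $\delta n+O(1)$, centred at a lattice site. Let $T^+$ be its $2\delta n$-neighbourhood. The annulus $T^+\setminus T$ consists of $\Sigma_x$, its image under the point reflection about the centre of $T$, and two end pieces. By the same cutting,
\[
\ln X(T,T^+)=2\ln X(\Sigma_x)+O(\delta n).
\]

Apply (\ref{mlr}) to the event that $T$ is crossed lengthwise by an open path. Its wired probability tends to one, because the dual clusters of $\phi^1$ have exponential tails. Its free probability is at most $e^{-n\nu(x)+C\delta n}$, by a union bound over the endpoints. So $Y'(T,T^+)\le2e^{-n\nu(x)+C\delta n}$, and the same holds for $Y$ by duality. Therefore $\ln X(\Sigma_x)\le-n\nu(x)+C\delta n$. Summing over the sides proves (\ref{poly}).

\subsection{Filling a polygon}

From here to the end of the next subsection we dualize, and study open clusters under free measures. Let $Q_n$ be the graph formed by the unit squares that meet the interior of $nQ$. Its boundary is a cycle through the corners of $nQ$. We show that
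\be
\phi^0_{Q_n}(\text{all corners are connected})\le e^{-nW(Q)+o(n)}.
\label{corners}
\ee
The idea is that a cluster joining the corners can be made to fill the polygon at negligible cost.

Fix a side, with corners $x$ and $y$. Its \emph{arc} is the part of the boundary cycle that runs along it. Let $\Lambda_n$ be the set of bonds outside $Q_n$ that touch the arc. Let $H$ be the increasing event that no dual path enters $Q_n$ through the arc and, staying in $Q_n$, reaches distance $\delta n$ from the side. We first prove
\be
\phi^1(H\mid\Lambda_n\text{ closed})\ge e^{-o(n)}.
\label{hug}
\ee

Let $E$ be the set of bonds within distance $\delta n/2$ of the side. The arc is periodic, so $\Lambda_n$ is a union of $\lfloor n/k\rfloor$ translates of $\Lambda_k$, up to $O(n/k+k)$ bonds. As a box grows, the wired probability that $\Lambda_k$ is closed converges to $\phi^1(\Lambda_k\text{ closed})$. FKG and finite energy then give
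\[
\liminf_n\frac1n\ln\phi^1_E(\Lambda_n\text{ closed})\ge\frac1k\ln\phi^1(\Lambda_k\text{ closed})-\frac Ck
\]
for every $k$. Taking the upper limit in $k$, we get $\phi^1_E(\Lambda_n\text{ closed})\ge e^{-o(n)}\phi^1(\Lambda_n\text{ closed})$.

With $\phi^1$-probability tending to one, an open circuit outside $E$ surrounds $E$ within distance $\delta n$ of the side. This event implies $H$ and depends only on bonds outside $E$. Given those bonds, $\Lambda_n$ is closed with probability at least $\phi^1_E(\Lambda_n\text{ closed})$. This proves (\ref{hug}).

Now let $S$ be any increasing event in $Q_n$ that implies $x\leftrightarrow y$. Under $\phi^0_{Q_n}$, reveal the open path from $x$ to $y$ that is farthest from the arc, and everything beyond it. The remaining bonds have wired boundary conditions along the path and free ones along the arc. This is the largest boundary condition compatible with $\Lambda_n$ being closed. Their law therefore dominates that of $\phi^1(\,\cdot\mid\Lambda_n\text{ closed})$.

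A dual path cannot cross the revealed open path, so $H$ depends only on the remaining bonds. By (\ref{hug}) and FKG for the conditional law,
\[
\phi^0_{Q_n}(S\cap H)\ge e^{-o(n)}\phi^0_{Q_n}(S).
\]
Apply this to the sides in turn, starting from the event in (\ref{corners}). Its probability is at most $e^{o(n)}$ times that of the event $H_{\rm all}$ that $H$ holds for every side.

Reveal the dual clusters attached to the outside of $Q_n$. They determine $H_{\rm all}$, and on this event they avoid $F=[nQ^{-2\delta}]$. The remaining bonds have a wired measure on a subset of $Q_n$. Hence
\[
\phi^0_{Q_n}(H_{\rm all})\,\phi^1_{Q_n}(F\text{ open})\le\phi^0_{Q_n}(F\text{ open}),
\]
that is, $\phi^0_{Q_n}(H_{\rm all})\le Y'(F,Q_n)$. By (\ref{sandwich}) and (\ref{poly}) this is at most $e^{-nW(Q)+C\delta n}$. As $\delta$ is arbitrary, (\ref{corners}) follows.

\subsection{Proof of Proposition \ref{p1}(b) and (c)}

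Suppose that the hull $K$ of the cluster of the origin has $w\le W(K)<w+1$. Fix a large $k$ and put $n=\lceil w/k^2\rceil$. Constants written $C$ are now independent of $k$.

Going round $K$, select $O(k)$ of its corners so that the boundary between two consecutive ones is either a single segment, or has length at most $w/k$ and turns by at most $1/k$. Then $K$ lies within distance $n$ of the polygon that they span. Around each selected corner place a square of side $5n$, with corners in $n\mathbb Z^2$, whose interior contains the closed disc of radius $n$ about that corner. Let $nQ$ be the convex hull of these squares. Then:
\begin{itemize}
\item $Q$ belongs to a finite family that depends only on $k$;
\item $K$ lies in the interior of $nQ$, and $w\le nW(Q)\le w+Cn$;
\item $nQ$ has $O(k)$ corners, each within distance $Cn$ of the cluster.
\end{itemize}

Fix $Q$, and reveal all clusters that are not contained in the interior of $nQ$. What remains is a free measure on a subset of $Q_n$. The probability that our cluster is assigned to $Q$ is therefore at most $\phi^0_{Q_n}({\cal G})$. Here ${\cal G}$ is the increasing event that some cluster comes within distance $Cn$ of every corner. Opening $O(n)$ bonds near each corner connects all the corners. By finite energy and (\ref{corners}),
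\be
\phi^0_{Q_n}({\cal G})\le e^{Ckn-nW(Q)+o(n)}\le e^{-w+Cw/k+o(w)}.
\label{near}
\ee
Taking $k$ large and summing over $Q$ and over unit intervals of $w$ proves (b).

In (c), the dual measure is free, with parameter $\sqrt q\,e^{\epsilon}$, and is conditioned on a decreasing event. Here $\epsilon=\ln(\sqrt q/v)\sim(\beta_c-\beta)/p_c$, with $p_c=1-e^{-\beta_c}$. By FKG the same exploration bounds the probability by
\[
\phi^0_{Q_n}\big(1_{\cal G}\,e^{\epsilon|\omega|}\big)\big/\phi^0_{Q_n}\big(e^{\epsilon|\omega|}\big).
\]

The graph $Q_n$ has $2|nQ|+O(n)$ bonds, and the bond densities of $\phi^0$ and $\phi^1$ are $p_ce_d/2$ and $p_ce_o/2$. By Jensen's inequality, the denominator is at least $\exp[\epsilon(p_ce_d-\eta)|nQ|]$ for large $n$. Comparison with independent wired boxes of large fixed size shows that $|\omega|\le(p_ce_o+\eta)|nQ|$, except with probability $e^{-cn^2}$. For large $w$ and small $h$, the exceptional event contributes less than $e^{-w}$.

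The ratio is thus at most $e^{-w}+\phi^0_{Q_n}({\cal G})\,e^{(1+C\eta)h|nQ|}$. For $w\le2A/h$, Minkowski's inequality gives
\[
h|nQ|\le\frac{h\,(w+Cn)^2}{4A}\le\Big(\frac12+\frac C{k^2}\Big)w .
\]
Together with (\ref{near}) this proves (c). $\square$

\subsection{Proof of Proposition \ref{p2}}

Couple $\mu_c$ with $\phi^1_E$. Call a dual cluster \emph{large} if its hull has $W\ge L^{1/4}$. Let $\Sigma$ be the sum of $W$ over the large clusters. Let $uL^2$ be the area of $LD$ covered by their hulls.

Reveal the dual clusters one at a time. Proposition \ref{p1}(b) applies at each of the $O(L^2)$ steps, so for large $L$
\[
\phi^1_E\big(e^{(1-2\eta)\Sigma}\big)\le\Big(1+Ce^{-\eta L^{1/4}}\Big)^{CL^2}\le2 .
\]
By (\ref{iso}), $\Sigma\ge L\iota(u)$. This gives the bound on $\mu_c(u\ge s)$. It also allows us to assume $\Sigma\le L\ln L$.

Tile the plane by squares of side $\lfloor L^{1/3}\rfloor$, bounded by lines of the dual lattice. At most $CL^{3/4}\ln L$ tiles meet the boundary of $LD$ or of a large hull. Their total area is $o(L^2)$, and we discard them. Every other tile in $LD$ is either \emph{covered} by a large hull or \emph{uncovered}. Let $(a_t,m_t)$ be the values of $(a,m)$ computed within the tile $t$ and normalized by its area. The bonds between tiles contribute $o(1)$ to $a$.

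\emph{All tiles.} Given arbitrary spins outside a tile, the law of a fixed window far from its boundary is asymptotically that of a Gibbs state. Each Gibbs state is a mixture of the $q+1$ ergodic states. In a large window, $(a,m)$ is therefore close with high probability to one of
\[
(0,m_c),\qquad\big(0,-m_c/(q-1)\big),\qquad(1,0).
\]
Averaging over windows, we find with conditional probability $1-o(1)$ that
\be
-\eta\le a_t\le1+\eta,\qquad|m_t|\le m_c(1-a_t)+\eta .
\label{triangle}
\ee
There are of order $L^{4/3}$ tiles, and the bound is uniform in the spins outside each of them. The probability that more than a fraction $\eta$ of them violate (\ref{triangle}) is thus at most $e^{-L^{4/3}}$ for large $L$.

\emph{Uncovered tiles.} Reveal the dual clusters that meet the tile boundaries. The remaining bonds have independent wired measures in the different tiles. Call a tile \emph{clean} if it meets the hull of no revealed large cluster. Every uncovered tile is clean.

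The \emph{core} of a tile consists of its sites farther than $CL^{1/4}$ from its boundary. No revealed cluster meets or surrounds the core of a clean tile. A site of that core is therefore connected to the walls, unless an unrevealed dual circuit inside the tile surrounds it. It follows that the spins in the cores of clean tiles are conditionally independent from tile to tile. Far from the edge of the core, their local law converges to the first ordered state.

By ergodicity, $(a_t,m_t)$ is within $\eta$ of $(0,m_c)$ with conditional probability $1-o(1)$. Again, the probability that this fails for more than a fraction $\eta$ of all tiles is at most $e^{-L^{4/3}}$.

The covered tiles have total area $(u+o(1))L^2$, and the uncovered ones have total area $(|D|-u+o(1))L^2$. Summing (\ref{triangle}) over the former, and the values $(0,m_c)$ over the latter, gives (\ref{constraint}) with $C\eta$ in place of $\eta$. $\square$

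\end{document}
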